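\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate,geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ppi}{\boldsymbol{\pi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Branching geodesics in $RCD(K,\infty)$ spaces]
{Branching geodesics under dimension-free Riemannian curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $K\in\R$ we construct a compact $RCD(K,\infty)$ space in which almost every pair of points is joined by uncountably many geodesics, all of which branch. The space is a measured Gromov-Hausdorff limit of closed Riemannian manifolds with Ricci curvature at least $K$. Thus Deng's nonbranching theorem has no dimension-free version, and a question of Rajala has a negative answer. We also show that the Brenier-McCann theorem fails in such limits, that they can contain any closed Riemannian or sub-Riemannian manifold isometrically, and that an $RCD(K,\infty)$ space of Hausdorff dimension three can have branching geodesics.
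\end{abstract}

\maketitle

\section{Introduction}

The lower Ricci curvature bounds of Sturm \cite{St} and of Lott and Villani \cite{LV09} are stable under measured Gromov-Hausdorff convergence, but they allow geodesics to branch. Many of the early theorems, such as the local Poincar\'e inequality of \cite{LV07}, therefore carried nonbranching as a separate hypothesis. Its main use was to guarantee that almost every pair of points is joined by only one geodesic. Rajala \cite{R} removed the hypothesis from the Poincar\'e inequality. He also took up the opposite approach, which is to derive uniqueness of geodesics from a stronger curvature condition that is still stable.

The standard condition of this kind is now the Riemannian condition $RCD(K,\infty)$ of Ambrosio, Gigli and Savar\'e \cite{AGS}, together with its finite dimensional versions $RCD(K,N)$. It excludes the branching examples built from non-Euclidean norms, such as those in \cite{Oh,KR,Ma}. For $N<\infty$ the approach has succeeded completely. Rajala \cite{R} showed that convexity of the R\'enyi entropy along all Wasserstein geodesics forces every point to be joined to almost every other point by a unique geodesic. Gigli, Rajala and Sturm \cite{GRS} proved the same in $RCD(K,N)$ spaces. Finally Deng \cite{De}, building on the work of Colding and Naber \cite{CN}, proved that $RCD(K,N)$ spaces are nonbranching.

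For $N=\infty$ the main known result is due to Rajala and Sturm \cite{RS}. It says that an $RCD(K,\infty)$ space is \emph{essentially} nonbranching: the optimal transport between two absolutely continuous measures is unique and uses a nonbranching set of geodesics. This settles the first of the two questions in \cite[Section 1.1]{R}. To our knowledge it has remained open whether $RCD(K,\infty)$ spaces are nonbranching, even for limits of Riemannian manifolds of unbounded dimension. The second question in \cite[Section 1.1]{R} has also remained open. It asks whether geodesics are unique between $m\otimes m$-almost all pairs of points in a space $(X,d,m)$ where the Shannon entropy is convex along all Wasserstein geodesics.

We show that both answers are negative. Let $\cL(K)$ be the class of compact metric measure spaces $(X,d,m)$, with $m$ a probability measure of full support, that are measured Gromov-Hausdorff limits of closed connected Riemannian manifolds with $\Ric\ge K$ and normalized volume measures. No bound is imposed on the dimensions. Every space in $\cL(K)$ is an $RCD(K,\infty)$ space, and for $K\ge0$ its Shannon entropy is convex along all Wasserstein geodesics.

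\begin{theorem}\label{thm:main}
For every $K\in\R$ there is a space $(X,d,m)\in\cL(K)$ with the following property. For $m\otimes m$-almost every $(x,x')\in X\times X$ and for every geodesic $\gamma\colon[0,1]\to X$ from $x$ to $x'$, there are uncountably many geodesics that agree with $\gamma$ on $[0,\frac13]\cup[\frac23,1]$.
\end{theorem}

Since the space is a limit of smooth manifolds, no strengthening of the $RCD(K,\infty)$ condition can exclude it while remaining stable and valid on all closed manifolds with $\Ric\ge K$. Hence no such condition implies nonbranching, or even uniqueness of geodesics for a set of pairs of positive measure.

The same method settles the corresponding problem for optimal maps. The theorem of Brenier \cite{Br} and McCann \cite{Mc} gives an optimal map from an absolutely continuous measure to an arbitrary one. It holds in $RCD(K,N)$ spaces with $N<\infty$ by \cite{GRS}. In $RCD(K,\infty)$ spaces it is known when the target is absolutely continuous as well \cite{RS}. This extra assumption cannot be dropped.

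\begin{theorem}\label{thm:monge}
For every $K\in\R$ there are a space $(X,d,m)\in\cL(K)$, a compact set $A\subset X$ with $m(A)>0$ and a Borel probability measure $\nu$ on $X$ with the following property. For each $p\in(1,\infty)$ there is exactly one optimal plan from $m(A)^{-1}m|_A$ to $\nu$ for the cost $d^p$, and this plan is not induced by a map.
\end{theorem}

Earlier examples without optimal maps \cite{KR,Ma} satisfy the measure contraction property or the weak curvature-dimension condition, but they are not Riemannian.

\subsection{Geodesic subspaces}

Branching is one instance of a more general flexibility of the dimension-free bound. By an isometric embedding we mean a map that preserves distances.

\begin{theorem}\label{thm:embed}
Let $Z$ be a compact geodesic space that admits a continuous injective map into $\ell^2$ preserving the lengths of all curves. Then for every $K\in\R$ the space $Z$ embeds isometrically into some space in $\cL(K)$.
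\end{theorem}

The hypothesis holds for finite connected metric graphs, for closed Riemannian manifolds by Nash's theorem \cite{Na}, and for closed sub-Riemannian manifolds by a theorem of Le Donne \cite{LD}.

The spaces that we construct for these three theorems are infinite dimensional. For branching alone this is not necessary.

\begin{theorem}\label{thm:three}
For every $K\in\R$ there is an $RCD(K,\infty)$ space, with a measure of full support, that is bi-Lipschitz to $S^2\times[-1,1]$ and contains branching geodesics.
\end{theorem}

In this example the branching takes place on the boundary, so it leaves the following question open.

\begin{question}
Are geodesics unique between $m\otimes m$-almost all pairs of points in an $RCD(K,\infty)$ space of finite Hausdorff dimension?
\end{question}

Section \ref{sec:prelim} collects the known facts that we use. Section \ref{sec:curv} contains the curvature estimate behind the constructions. Theorems \ref{thm:main} and \ref{thm:monge} are proved in Section \ref{sec:main}, and Theorems \ref{thm:embed} and \ref{thm:three} in Section \ref{sec:sub}.

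\section{Preliminaries}\label{sec:prelim}

\subsection{Geodesics}
Curves are defined on $[0,1]$ unless otherwise stated, and geodesics are minimizing and have constant speed. A space is \emph{nonbranching} if any two geodesics that agree on $[0,t]$ for some $t>0$ are equal. The energy of a curve is
\[
E(\gamma)=\sup\sum_i\frac{d(\gamma(t_{i-1}),\gamma(t_i))^2}{t_i-t_{i-1}},
\]
where the supremum is over partitions of $[0,1]$. We have $E(\gamma)\ge d(\gamma(0),\gamma(1))^2$, with equality exactly for geodesics. On a Riemannian manifold $(M,g)$ a curve of finite energy is absolutely continuous and $E(\gamma)=\int_0^1g(\dot\gamma,\dot\gamma)\,dt$.

\subsection{Riemannian curvature bounds}
A space is $RCD(K,\infty)$ if it satisfies $CD(K,\infty)$ and its Cheeger energy is quadratic. We use only the following facts. The condition holds on a compact connected Riemannian manifold with measure $e^{-V}\vol_g$ if $\Ric_g+\Hess V\ge Kg$ and the boundary is empty or convex \cite{AGS,Han}. It passes to measured Gromov-Hausdorff limits of compact spaces with probability measures \cite{AGS}. It implies that the Shannon entropy is $K$-convex along every Wasserstein geodesic \cite{AGS,DS}.

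The class $\cL(K)$ is closed under finite products. By a diagonal argument it is also closed under measured Gromov-Hausdorff limits with full support. If $(X,d,m)\in\cL(1)$ and $\varrho^{-2}\ge K$, then $(X,\varrho d,m)\in\cL(K)$.

\subsection{Weighted manifolds}
A \emph{weighted manifold} is a closed connected Riemannian manifold $(M,g)$ with a probability measure $\mu=e^{-V}\vol_g$, where $V$ is smooth. We write $\Ric_{g,\mu}=\Ric_g+\Hess V$. A strict inequality between quadratic forms means that the difference is positive definite. The unit sphere is denoted by $(S^q,g_{S^q})$.

Consider a warped product $\bar g+f^2g_{S^q}$ and a function $V$ on its base. The tensor $\Ric+\Hess V$ has no mixed terms. Its horizontal part and its value on a unit vertical vector are, respectively,
\begin{equation}\label{eq:warp}
\begin{gathered}
\Ric_{\bar g}-q\frac{\Hess f}{f}+\Hess V,\\
(q-1)\frac{1-|\nabla f|^2}{f^2}-\frac{\Delta f}{f}+\frac{\langle\nabla V,\nabla f\rangle}{f},
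\end{gathered}
\end{equation}
where all derivatives are taken with respect to $\bar g$; see \cite[Section 9.J]{Be}. The next lemma is an observation of Lott \cite{Lo}.

\begin{lemma}\label{lma:lott}
A weighted manifold with $\Ric_{g,\mu}>Kg$ belongs to $\cL(K)$.
\end{lemma}
\begin{proof}
By \eqref{eq:warp} the horizontal Ricci tensor of $g+\eps^2e^{-2V/q}g_{S^q}$ equals $\Ric_{g,\mu}-\frac1q\,dV^2$, which exceeds $Kg$ for a large fixed $q$. As $\eps\to0$ the vertical Ricci curvature tends uniformly to $+\infty$, and the manifolds with their normalized volumes converge to $(M,g,\mu)$.
\end{proof}

\subsection{Towers of spheres}
Let $(M_0,G_0)$ be a complete connected Riemannian manifold. A \emph{tower} over it is a sequence of Riemannian manifolds
\[
M_k=M_{k-1}\times S^{N_k},\qquad G_k=G_{k-1}^{z}+R_k^2g_{S^{N_k}},\qquad \sum_kR_k<\infty .
\]
Here $G_{k-1}^z$ is a metric on $M_{k-1}$ that depends smoothly on $z\in S^{N_k}$. We require that $G_{k-1}^z\ge G_{k-1}$ for all $z$, and that $G_{k-1}^z=G_{k-1}$ for at least one $z$. We regard the distance $d_k$ and the energy $E_k$ of $M_k$ as defined on $X=M_0\times\prod_kS^{N_k}$ through the projection.

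\begin{lemma}\label{lma:tower}
The functions $d_k$ increase uniformly to a proper geodesic distance $d$ on $X$. It induces the product topology, and its energy is $E=\lim_kE_k$. Suppose moreover that $m$ is a product measure on $X$ whose projections $m_k$ make each $M_k$ a weighted manifold with $\Ric_{G_k,m_k}>KG_k$. Then $(X,d,m)\in\cL(K)$.
\end{lemma}
\begin{proof}
Travelling through a slice where $G_{k-1}^z=G_{k-1}$ shows that
\[
d_{k-1}\le d_k\le d_{k-1}+2\pi R_k.
\]
This gives the uniform convergence and identifies the topology. In particular closed bounded sets are compact. Limit points of $d_k$-midpoints are $d$-midpoints, so $X$ is geodesic. The formula for $E$ follows by exchanging two suprema. In the last claim $m$ has full support and $(M_k,d_k,m_k)$ converges to $(X,d,m)$, so Lemma \ref{lma:lott} applies.
\end{proof}

\section{Proof for the curvature bound}\label{sec:curv}

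We first describe the idea. We multiply a manifold $M$ by a small sphere of large dimension, weighted so that its mass concentrates at height $\frac12$. Above this height we let the metric of $M$ increase. The height function is strongly superharmonic there, and this compensates for whatever curvature the new metrics on $M$ have. Two independent random points of the sphere lie near height $\frac12$, but the geodesic between them rises above height $\frac35$. It therefore passes through a region of very small measure in which we are free to change the geometry. After infinitely many such steps the metric in this region is merely continuous, and geodesics of continuous metrics can branch.

Several ingredients have precedents. Perelman \cite[Section 6]{Pe} used a sphere of large dimension to make the first derivative of a family of metrics contribute to the Ricci tensor. Pro and Wilhelm \cite{PW} showed that a warped fibre can hide negative Ricci curvature of the base. Hupp, Naber and Wang \cite{HNW} built singular limit spaces by iterating warped product constructions in a fixed dimension. The failure of uniqueness for geodesics of metrics of low regularity is classical \cite{HW}.

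Let $\zeta\colon S^N\to[-1,1]$ be the last coordinate. Let $\sigma_N$ be the probability measure on $S^N$ proportional to $e^{2N\zeta/3}\vol$.

\begin{lemma}\label{lma:curv}
Let $(M,g,\mu)$ be a weighted manifold with $\Ric_{g,\mu}>Kg$, and let $R>0$. Let $(g_\tau)_{\tau\in[-1,1]}$ be a smooth family of metrics on $M$ with $g_\tau=g$ for $\tau\le\frac12$ and $\partial_\tau g_\tau>0$ for $\tau>\frac12$. Then for all large $N$ the metric $G=g_{\zeta(z)}+R^2g_{S^N}$ on $M\times S^N$ satisfies $\Ric_{G,\mu\otimes\sigma_N}>KG$.
\end{lemma}
\begin{proof}
Write $\Ric^{(N)}=\Ric_{G,\mu\otimes\sigma_N}$ and $\zeta=\cos(r/R)$. Away from the poles $G=\bar g+f^2g_{S^{N-1}}$, where
\[
\bar g=dr^2+g_\zeta\quad\text{on }M\times(0,\pi R),\qquad f=R\sin(r/R).
\]
If $\mu=e^{-U(\cdot,\tau)}\vol_{g_\tau}$, then $\mu\otimes\sigma_N=e^{-V}\vol_G$ with $V=U(x,\zeta)-\frac23N\zeta+\text{const}$. Note that $\bar g$, $f$ and $U$ do not depend on $N$.

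Put $\dot g=\partial_\tau g_\tau|_{\tau=\zeta}$. For a function $u$ of $r$ we have $\Hess_{\bar g}u=u''dr^2+\frac12u'\zeta'\dot g$. By \eqref{eq:warp}, increasing $N$ by one adds
\[
-\frac{\Hess f}{f}-\frac23\Hess\zeta=\frac{3+2\zeta}{3R^2}\,dr^2+\frac{(2\zeta-1)(\zeta+2)}{6R^2}\,\dot g
\]
to the horizontal part of $\Ric^{(N)}$, and it adds
\[
\frac{1-f'^2}{f^2}-\frac23\,\frac{\zeta'f'}{f}=\frac{3+2\zeta}{3R^2}
\]
to its value on a unit vertical vector.

Let $v$ be a unit tangent vector of $M\times S^N$ away from the poles. Choose a unit tangent vector $\tilde v$ of $M\times S^2$ with the same horizontal part. Then
\begin{equation}\label{eq:affine}
\Ric^{(N)}(v,v)=\Ric^{(2)}(\tilde v,\tilde v)+(N-2)\,Q(\tilde v,\tilde v),
\end{equation}
where
\[
Q=\frac{3+2\zeta}{3}\,g_{S^2}+\frac{(2\zeta-1)(\zeta+2)}{6R^2}\,\dot g .
\]
The form $Q$ is continuous and nonnegative on all of $M\times S^2$. It vanishes only on vectors tangent to $M$ at points with $\zeta\le\frac12$. The weighted manifold is a product on $\{\zeta<\frac12\}$, so by continuity $\Ric^{(2)}=\Ric_{g,\mu}>K$ on all such unit vectors.

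The unit tangent bundle of $M\times S^2$ is compact. Hence $Q$ has a positive lower bound on the part of it where $\Ric^{(2)}\le K$. For large $N$ the right-hand side of \eqref{eq:affine} is therefore bounded below by a constant larger than $K$. This bound extends to the poles by continuity.
\end{proof}

Call a pair $(z,z')\in S^N\times S^N$ \emph{$\delta$-typical} if
\[
|\zeta(z)-\tfrac12|\le\delta,\qquad|\zeta(z')-\tfrac12|\le\delta,\qquad|\langle z,z'\rangle-\tfrac14|\le\delta .
\]

\begin{lemma}\label{lma:typical}
\begin{enumerate}[(i)]
\item For each $\delta>0$ the $\sigma_N\otimes\sigma_N$-measure of the set of $\delta$-typical pairs tends to $1$ as $N\to\infty$.
\item There is $\delta>0$ such that the following holds for all $N\ge3$. If a curve $c$ in $S^N$ joins a $\delta$-typical pair $(z,z')$ and $E(c)\le d(z,z')^2+\delta$, then $\zeta(c(t))>\frac35$ for all $t\in[\frac13,\frac23]$.
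\end{enumerate}
\end{lemma}
\begin{proof}
(i) The law of $\zeta$ has density proportional to $e^{4\tau/3}\big(\sqrt{1-\tau^2}\,e^{2\tau/3}\big)^{N-2}$. The expression in parentheses has its only maximum at $\tau=\frac12$, so $\zeta\to\frac12$ in probability. The directions of the first $N$ coordinates of $z$ and $z'$ are independent and uniform on $S^{N-1}$. Their inner product has second moment $1/N$. Hence $\langle z,z'\rangle\to\frac14$ in probability.

(ii) The point $c(t)$ satisfies
\[
\frac{d(z,c(t))^2}{t}+\frac{d(c(t),z')^2}{1-t}\le d(z,z')^2+\delta .
\]
The points $z$, $z'$, $c(t)$ and the north pole lie on a great $3$-sphere. By compactness of $S^3$ and of $[\frac13,\frac23]$, it suffices to show that this inequality implies $\zeta(c(t))>\frac35$ when $\delta=0$. In that case $c(t)$ is the point at time $t$ of the geodesic from $z$ to $z'$, whose length is $\alpha=\arccos\frac14<\frac\pi2$. Thus
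\[
\zeta(c(t))=\frac{\sin((1-t)\alpha)+\sin(t\alpha)}{2\sin\alpha}
=\sqrt{\tfrac25}\,\cos\big((t-\tfrac12)\alpha\big)\ge\sqrt{\tfrac25}\,\cos\tfrac{\pi}{12}>\tfrac35 .\qedhere
\]
\end{proof}

\section{Proof for the branching of typical geodesics}\label{sec:main}

We construct a space whose typical geodesics follow a prescribed family of planar curves. Theorems \ref{thm:main} and \ref{thm:monge} then follow from two choices of this family.

Let $I=[-\frac32,\frac32]$. A nonempty compact set $\Gamma\subset C^1(I;\R^2)$ is \emph{admissible} if for all $y,\tilde y\in\Gamma$ and $s\in I$
\begin{enumerate}[(a)]
\item $y'(s)=0$ whenever $|s|\ge\frac15$,
\item $y'(s)=\tilde y'(s)$ whenever $y(s)=\tilde y(s)$.
\end{enumerate}
Fix such a set, and let $\Sigma=\{(s,y(s)):s\in I,\ y\in\Gamma\}$. By compactness $I\times\Gamma\to\Sigma$ is a quotient map, so $w(s,y(s))=y'(s)$ defines a continuous function on $\Sigma$. By (a) and Tietze's theorem it extends to a continuous function $w\colon\R\times\R^2\to\R^2$ with compact support in $\{|s|<\frac14\}$.

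\subsection{The construction}
Let $\delta$ be given by Lemma \ref{lma:typical}(ii). Fix $\eps>0$ with $60\eps\le\delta$ and $\sqrt{8\eps}<\frac1{20}$, and put
\[
R_k=2^{-k},\qquad c_k=\eps4^{-k}\qquad(k\ge1).
\]
Choose smooth functions $\eta,\chi\colon[-1,1]\to[0,1]$ as follows. The function $\eta$ vanishes on $[-1,\frac12]$ and has $\eta'>0$ on $(\frac12,1]$. The function $\chi$ vanishes on $[-1,\frac{11}{20}]$ and equals $1$ on $[\frac35,1]$. Then $|\chi'|\le\Lambda\eta'$ for some constant $\Lambda$.

Write the round metric of $S^3$ as $ds^2+\cos^2s\,|dy|^2$, where $s\in[-\frac\pi2,\frac\pi2]$ and $y\in S^2$. Identify $\R^2$ with the complement of a point in $S^2$ by a dilation followed by the inverse stereographic projection. Then $\Sigma$ is a compact subset of $S^3$, and $w$ is an $s$-dependent vector field on $S^2$. We take the dilation factor so small that the supremum norm of $w$ in the round metric satisfies $\|w\|<c_1/(2\Lambda)$.

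Choose smooth fields $v_k$ with compact support in $\{|s|<\frac14\}$ and $\|v_k-w\|<c_{k+1}/(2\Lambda)$, starting with $v_0=0$. The fields $w_k=v_k-v_{k-1}$ satisfy
\begin{equation}\label{eq:wk}
\|w_k\|<c_k/\Lambda,\qquad\sum_{k\ge1}w_k=w\quad\text{uniformly}.
\end{equation}
Let $\psi\ge0$ be a smooth function on $S^3$ whose zero set is exactly $\Sigma$. For a smooth field $v$ supported in $\{|s|<\frac14\}$ define a smooth metric on $S^3$ by
\[
g[v]=(1+\psi)\big(ds^2+\cos^2s\,|dy-v\,ds|^2\big).
\]
After multiplying $\psi$ by a small constant, the metric $G_0=g[0]$ has $\Ric>G_0$. Let $m_0$ be its normalized volume.

On $M_k=S^3\times S^{N_1}\times\dots\times S^{N_k}$ write $\zeta_i=\zeta(z_i)$ and define
\begin{gather*}
F_{j,k}=\exp\sum_{j<i\le k}c_i\eta(\zeta_i),\qquad w^{(k)}=\sum_{i\le k}\chi(\zeta_i)w_i,\\
G_k=F_{0,k}\,g[w^{(k)}]+\sum_{j=1}^kF_{j,k}R_j^2\,g_{S^{N_j}},\qquad m_k=m_{k-1}\otimes\sigma_{N_k}.
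\end{gather*}
The dimensions are chosen inductively. We have $G_k=g_{\zeta_k}+R_k^2g_{S^{N_k}}$, where $g_\tau$ is a family of metrics on $M_{k-1}$ that does not depend on $N_k$ and equals $G_{k-1}$ for $\tau\le\frac12$. The inequality $2ab\le a^2+b^2$ gives
\[
\partial_\tau\, g[v+\chi(\tau)w_k]\ge-|\chi'(\tau)|\,\|w_k\|\,g[v+\chi(\tau)w_k].
\]
Hence, by \eqref{eq:wk},
\[
\partial_\tau g_\tau\ge\big(c_k\eta'(\tau)-|\chi'(\tau)|\,\|w_k\|\big)g_\tau>0\qquad\text{for }\tau>\tfrac12 .
\]
By Lemmas \ref{lma:curv} and \ref{lma:typical}(i) we can choose $N_k\ge3$ so that $\Ric_{G_k,m_k}>G_k$ and so that the $\delta$-typical pairs in $S^{N_k}$ have measure at least $1-4^{-k}$.

Put $\Omega=\prod_kS^{N_k}$ and $\sigma=\bigotimes_k\sigma_{N_k}$. Lemma \ref{lma:tower} gives a space
\[
(X,d,m)\in\cL(1),\qquad X=S^3\times\Omega,\qquad m=m_0\otimes\sigma .
\]
The compact set
\[
\cT=\{(z,z')\in\Omega\times\Omega:(z_k,z'_k)\text{ is $\delta$-typical for every }k\}
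\]
has $\sigma\otimes\sigma(\cT)\ge\frac23$.

\subsection{Geodesics of the limit}
We compare $X$ with a space in which the variable $y$ is absent. The metrics
\[
H_k=F_{0,k}\,ds^2+\sum_{j=1}^kF_{j,k}R_j^2\,g_{S^{N_j}}
\]
form a tower over $\R$. Let $(B,d_B)$, with $B=\R\times\Omega$, be its limit. Since $g[v]\ge ds^2$, the map
\[
P\colon X\to B,\qquad P(s,y,z)=(s,z),
\]
is $1$-Lipschitz. By monotone convergence the energy of a geodesic $\beta=(s,z)$ of $B$, or of any curve with absolutely continuous coordinates, is
\begin{equation}\label{eq:EB}
E(\beta)=\int_0^1\Big(F_0\dot s^2+\sum_{j\ge1}F_jR_j^2|\dot z_j|^2\Big)dt,\qquad F_j=\lim_kF_{j,k}\in[1,e^\eps].
\end{equation}

\begin{lemma}\label{lma:B}
The space $B$ is nonbranching.
\end{lemma}
\begin{proof}
The metric $H_k$ is the warped product $R_k^2g_{S^{N_k}}+f^2H_{k-1}$ with $f=e^{c_k\eta(\zeta_k)/2}\ge1$. On the sphere of radius $R_k$ we have $|\nabla f|\le C2^{-k}$ and $|\Hess f(v,v)|\le C$ for unit vectors $v$. The constant $C$ is independent of $k$ and $N_k$.

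By the formula of Bishop and O'Neill \cite{BO}, each sectional curvature of a warped product is a convex combination of numbers of three kinds: sectional curvatures of the base, values $-\Hess f(v,v)/f$ with $|v|=1$, and values $(\kappa-|\nabla f|^2)/f^2$ with $\kappa$ a sectional curvature of the fibre. By induction the sectional curvatures of $H_k$ are at least $-C-C^2\sum_{j\le k}4^{-j}$. They are thus bounded below uniformly in $k$. The four point comparison inequality passes to the limit, so $B$ has curvature bounded below in the sense of Alexandrov. Such spaces are nonbranching \cite[Chapter 10]{BBI}.
\end{proof}

Let $J_-=[-1,-\frac{19}{20}]$ and $J_+=[\frac{19}{20},1]$. Call a geodesic $\beta=(s,z)$ of $B$ \emph{typical} if $s(0)\in J_-$, $s(1)\in J_+$ and $(z(0),z(1))\in\cT$.

\begin{lemma}\label{lma:lift}
Let $\beta=(s,z)$ be a typical geodesic.
\begin{enumerate}[(i)]
\item We have $s(t)\in I$ for all $t$. Moreover $s(t)<-\frac14$ for $t\le\frac13$, and $s(t)>\frac14$ for $t\ge\frac23$.
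\item For every $y\in\Gamma$ the curve $\beta^y(t)=(s(t),y(s(t)),z(t))$ is a geodesic of $X$ with the same length as $\beta$.
\item Let $\gamma$ be a geodesic of $X$ with $P\circ\gamma=\beta$ and with the same length as $\beta$. If $\gamma(0)\in\Sigma\times\Omega$, then $\gamma$ stays in $\Sigma\times\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $l=s(1)-s(0)\le2$. Replace $s$ in \eqref{eq:EB} by the affine function $\bar s$ with the same boundary values. Minimality of $\beta$ gives $\int\dot s^2\le e^\eps l^2$. Hence $\int(\dot s-l)^2\le8\eps$, and so $|s-\bar s|<\frac1{20}$. The claim follows because $|\bar s|\le1$, $\bar s\le-\frac3{10}$ on $[0,\frac13]$ and $\bar s\ge\frac3{10}$ on $[\frac23,1]$.

(ii) Comparing $\beta$ with a curve whose coordinates are all geodesics gives $E(\beta)\le e^\eps(4+\pi^2/3)\le20$. Now replace only the coordinate $z_k$ by a geodesic of $S^{N_k}$ with the same endpoints, and let $\alpha\le\pi$ be its length. In \eqref{eq:EB} the terms with $j>k$ do not change, and those with $0\le j<k$ grow at most by the factor $e^{c_k}$. By minimality,
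\[
R_k^2\int_0^1|\dot z_k|^2dt\le e^\eps R_k^2\alpha^2+20(e^{c_k}-1).
\]
Since $c_k=\eps R_k^2$, we obtain $E(z_k)\le\alpha^2+60\eps\le\alpha^2+\delta$. Lemma \ref{lma:typical}(ii) shows that
\begin{equation}\label{eq:on}
\chi(\zeta(z_k(t)))=1\qquad\text{for all }k\text{ and all }t\in[\tfrac13,\tfrac23].
\end{equation}

Along $\beta^y$ we have $\psi=0$ and $\dot y=w\dot s$. Therefore
\[
E_k(\beta^y)-E_k(\beta)=\int_0^1F_{0,k}\cos^2s\,|w-w^{(k)}|^2\,\dot s^2\,dt .
\]
For $t\notin[\frac13,\frac23]$ both $w$ and $w^{(k)}$ vanish, by (i). For $t\in[\frac13,\frac23]$ we have $w^{(k)}=w_1+\dots+w_k$, by \eqref{eq:on}. The integral thus tends to zero by \eqref{eq:wk}, and
\[
E(\beta^y)=E(\beta)=d_B(\beta(0),\beta(1))^2\le d(\beta^y(0),\beta^y(1))^2 .
\]
This proves (ii).

(iii) Write $\gamma(t)=(s(t),y(t),z(t))$. Then
\[
\int_0^1\big(\psi\dot s^2+\cos^2s\,|\dot y-w^{(k)}\dot s|^2\big)dt\le E_k(\gamma)-E_k(\beta)\longrightarrow0 .
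\]
It follows that $\dot s=0$ almost everywhere on $\{\psi>0\}$, and that $\dot y=0$ almost everywhere on $\{\dot s=0\}$. So $(s,y)$ is constant on every time interval that it spends outside the closed set $\Sigma$. As it starts in $\Sigma$, it never leaves.
\end{proof}

\subsection{Two families of curves}
Choose smooth functions $\theta_1,\theta_2,\theta_3\colon I\to[0,1]$ supported in $\{s<-\frac1{10}\}$, $\{|s|<\frac1{10}\}$ and $\{s>\frac1{10}\}$, respectively, such that
\[
\theta_1=1\text{ on }\{s\le-\tfrac15\},\qquad\theta_2(0)=1,\qquad\theta_3=1\text{ on }\{s\ge\tfrac15\}.
\]
Each $\theta_i'$ vanishes wherever $\theta_i$ does. The first family is a tube that is pinched twice.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathbb D\subset\R^2$ be the closed unit disc, and let
\[
\Gamma=\{\theta_1a+\theta_2b+\theta_3c:a,b,c\in\mathbb D\}.
\]
For $y\in\Gamma$ we have $y'(s)=\theta_i'(s)y(s)/\theta_i(s)$ if $\theta_i(s)>0$, and $y'(s)=0$ if all the $\theta_i$ vanish at $s$. So $\Gamma$ is admissible. In the corresponding space $X$ the set
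\[
W=\big\{\big((s,a,z),(s',c,z')\big):s\in J_-,\ s'\in J_+,\ a,c\in\mathbb D,\ (z,z')\in\cT\big\}
\]
has positive $m\otimes m$-measure.

Let $(x,x')\in W$. Any geodesic from $Px$ to $Px'$ is typical, and its lift along $\theta_1a+\theta_3c$ joins $x$ to $x'$. By Lemma \ref{lma:lift}(ii) we have $d(x,x')=d_B(Px,Px')$. Now let $\gamma$ be any geodesic from $x$ to $x'$. Since $P$ is $1$-Lipschitz, $\beta=P\circ\gamma$ is a typical geodesic of the same length. By Lemma \ref{lma:lift}(iii) the curve $\gamma$ stays in $\Sigma\times\Omega$.

By Lemma \ref{lma:lift}(i) there are times $\frac13<t_1<t_2<t_3<\frac23$ at which the $s$-coordinate of $\beta$ equals $-\frac1{10}$, $0$ and $\frac1{10}$. On $\Sigma$ the condition $s=\pm\frac1{10}$ forces $y=0$. Hence for every $b\in\mathbb D$ the geodesic $\beta^{\theta_2b}$ meets $\gamma$ at the times $t_1$ and $t_3$, and it has the same speed as $\gamma$. Replacing $\gamma$ by $\beta^{\theta_2b}$ on $[t_1,t_3]$ gives a geodesic whose $y$-coordinate at time $t_2$ is $b$. So the conclusion of the theorem holds for all pairs in $W$.

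To pass from positive measure to full measure, choose $\varrho>0$ with $\varrho^{-2}\ge K$. Equip $X^{\N}$ with the product measure and the distance
\[
\Big(\sum_{j\ge1}\varrho^24^{-j}d(x_j,x'_j)^2\Big)^{1/2}.
\]
This space is the limit of its finite subproducts, so it belongs to $\cL(K)$. A curve in it is a geodesic if and only if all its coordinates are geodesics. The events $(x_j,x_j')\in W$ are independent and have the same positive probability, so almost surely one of them occurs. Modifying a given geodesic in that coordinate proves the theorem for $X^{\N}$.
\end{proof}

The second family consists of pairwise disjoint forks, indexed by a Cantor set of positive measure.

\begin{proof}[Proof of Theorem \ref{thm:monge}]
By scaling we may assume that $K=1$. Let $\cC\subset[0,1]$ be a Cantor set of positive Lebesgue measure. Let $\varphi$ be an increasing homeomorphism from $\cC$ onto the set of numbers $\sum_{i\ge1}\epsilon_i10^{-i}$ with $\epsilon_i\in\{0,1\}$. The decimal digits of $\varphi(a_1)+2\varphi(a_2)$ determine $a=(a_1,a_2)\in\cC^2$. Let $\Gamma$ consist of the curves
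\[
y_a^\pm=\theta_1a+(1-\theta_1)\big(\varphi(a_1),\varphi(a_2)\big)\pm\theta_3\cdot(2,-1),\qquad a\in\cC^2 .
\]

The point $(s,y_a^\pm(s))$ determines $a$. Indeed, for $s\le0$ the $i$-th coordinate of $y_a^\pm(s)$ is a strictly increasing function of $a_i$. For $s\ge0$ its first coordinate plus twice its second equals $\varphi(a_1)+2\varphi(a_2)$. We thus have a map $\Sigma\to\cC^2$, which is continuous because $I\times\Gamma\to\Sigma$ is a quotient map. Furthermore $y_a^+(s)=y_a^-(s)$ only when $\theta_3(s)=0$, and then the derivatives agree. So $\Gamma$ is admissible. Let $X$ be the corresponding space.

By Fubini's theorem there is $z'\in\Omega$ such that the compact set
\[
A=J_-\times\cC^2\times\{z:(z,z')\in\cT\}
\]
has positive measure. Let $\mu=m(A)^{-1}m|_A$, $o=(1,z')\in B$ and $\lambda=\frac23$. The geodesics from $P(A)$ to $o$ form a compact set, so we can choose a geodesic $\beta_b$ from $b$ to $o$ as a Borel function of $b\in P(A)$. These geodesics are typical. For $x=(s,a,z)\in A$ let $\gamma_x^\pm$ be the lift of $\beta_{Px}$ along $y_a^\pm$. It starts at $x$. Put $T_\pm(x)=\gamma_x^\pm(\lambda)$. By Lemma \ref{lma:lift}(i) we have $T_+(x)\ne T_-(x)$. Define
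\[
\ppi=\tfrac12(\mathrm{id},T_+)_\#\mu+\tfrac12(\mathrm{id},T_-)_\#\mu,
\]
and let $\nu$ be its second marginal. The plan $\ppi$ is not induced by a map. We show that it is the only optimal plan.

For all $x,x'\in X$ the triangle inequality and convexity give
\begin{equation}\label{eq:dual}
\lambda^{1-p}d(x,x')^p\ge d_B(Px,o)^p-(1-\lambda)^{1-p}d_B(Px',o)^p .
\end{equation}
With $l=d_B(Px,o)$, equality holds if and only if $d(x,x')=\lambda l$ and $d_B(Px',o)=(1-\lambda)l$. By Lemma \ref{lma:lift}(ii) this is the case when $x'=T_\pm(x)$. The integral of the right-hand side of \eqref{eq:dual} depends only on the marginals. Hence $\ppi$ is optimal, and every optimal plan is concentrated on the pairs giving equality.

Suppose that $x,\tilde x\in A$ and that equality holds for $x$ and $x'=T_\pm(\tilde x)$. We claim that $x=\tilde x$. Since $d_B(Px',o)=(1-\lambda)l$, the geodesic $\gamma_{\tilde x}^\pm$ has length $l$. Let $\gamma$ follow a geodesic from $x$ to $x'$ on $[0,\lambda]$, and let it equal $\gamma_{\tilde x}^\pm$ on $[\lambda,1]$. It is $l$-Lipschitz, and $P\circ\gamma$ joins $Px$ to $o$. So both $\gamma$ and $P\circ\gamma$ are geodesics of length $l$. The geodesics $P\circ\gamma$ and $\beta_{P\tilde x}$ agree on $[\lambda,1]$, so they are equal by Lemma \ref{lma:B}. In particular $Px=P\tilde x$. By Lemma \ref{lma:lift}(iii) the curve $\gamma$ stays in $\Sigma\times\Omega$. The map $\Sigma\to\cC^2$ is constant along it, because $\cC^2$ is totally disconnected. Thus $x$ and $\tilde x$ also have the same $y$-coordinate, and the claim is proved.

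By the claim the Borel maps $T_+$ and $T_-$ are injective and have disjoint images. These images are Borel sets, and $\nu$ is concentrated on their union. Again by the claim, every optimal plan is concentrated on the pairs $(T_\pm^{-1}(x'),x')$. It is therefore determined by $\nu$, and equals $\ppi$.
\end{proof}

\section{Proof for the results on geodesic subspaces}\label{sec:sub}

For Theorem \ref{thm:embed} we place $Z$ over the north poles of a tower and increase the distances between its points step by step. The approximation from below is in the spirit of Petrunin's description of intrinsic isometries by inverse limits \cite{Pt}.

We regard $Z$ as a compact subset of $\ell^2$. Its distance $d_Z$ is then the induced length distance. Let $\Pi_n$ be the projection onto the first $n$ coordinates, and let $g_{\R^n}$ be the Euclidean metric.

\begin{lemma}\label{lma:Phi}
Let $\eps>0$. For all large $n$ there are finitely many functions $\Phi_i\in C_c^\infty(\R^n)$ such that $|\nabla\Phi_i|<1$ on $\Pi_nZ$ and
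\[
\max_i|\Phi_i(\Pi_np)-\Phi_i(\Pi_nq)|\ge d_Z(p,q)-\eps\qquad\text{for all }p,q\in Z .
\]
\end{lemma}
\begin{proof}
Let $U_n$ be the open $\frac1n$-neighbourhood of $\Pi_nZ$ in $\R^n$, and let $\rho_n$ be its length distance. Clearly $\rho_n(\Pi_np,\Pi_nq)\le d_Z(p,q)$. The sets $U_n$ converge to $Z$ in the Hausdorff distance of $\ell^2$, so their union is relatively compact. By the Arzel\`a-Ascoli theorem, constant speed curves of bounded length in $U_n$ subconverge to curves in $Z$. Lower semicontinuity of length then gives $\rho_n(\Pi_np,\Pi_nq)\to d_Z(p,q)$. The convergence is uniform, because these functions are $1$-Lipschitz in each variable.

Take a finite $\frac\eps4$-net $\{p_i\}$ in $Z$. For large $n$ the functions $\rho_n(\Pi_np_i,\cdot)$ satisfy the required inequality with $\frac34\eps$ in place of $\eps$. They are locally $1$-Lipschitz on $U_n$. It remains to mollify them, cut them off away from $\Pi_nZ$, and multiply them by a constant slightly smaller than one.
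\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Assume that $D=\diam Z>0$, and put $\eps_k=4^{-k}D$. We construct weighted manifolds $(M_k,G_k,m_k)$ with $\Ric_{G_k,m_k}>KG_k$, integers $n_k$ and smooth maps $j_k\colon\R^{n_k}\to M_k$. With $f_k=j_k\circ\Pi_{n_k}$ they will satisfy
\begin{equation}\label{eq:induction}
j_k^*G_k<g_{\R^{n_k}}\ \text{ on }\Pi_{n_k}Z,\qquad d_k(f_k(p),f_k(q))\ge d_Z(p,q)-\eps_k\ \text{ on }Z\times Z .
\end{equation}
We start with a small round $2$-sphere, $n_0=1$ and a constant map $j_0$.

Suppose that step $k$ is complete. Take $n=n_{k+1}>n_k$ and functions $\Phi_i$ from Lemma \ref{lma:Phi} with $\eps=\eps_{k+1}$. Let $\iota\colon\R^n\to S^n$ be the inverse stereographic projection, and set
\[
M'=M_k\times S^n,\qquad g=G_k+r^2g_{S^n},\qquad j=(j_k\circ\Pi_{n_k},\iota)\colon\R^n\to M'.
\]
Let $\mu$ be the product of $m_k$ and the normalized volume of $S^n$. Choose $r\le2^{-k}$ so small that $\Ric_{g,\mu}>Kg$ and that $j^*g<g_{\R^n}$ on $\Pi_nZ$. The map $j$ is an embedding. The functions $\Phi_i\circ\iota^{-1}$ extend smoothly to $S^n$, and so they define functions $\hat\Phi_i$ on $M'$ with $\hat\Phi_i\circ j=\Phi_i$.

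There is a smooth metric $h$ on $M'$ such that
\[
h>g,\qquad h>d\hat\Phi_i^2\ \text{ for all }i,\qquad j^*h<g_{\R^n}\ \text{ on }\Pi_nZ .
\]
Indeed, at a point of $j(\Pi_nZ)$ we can take the orthogonal sum of $\kappa g_{\R^n}$ on the image of $dj$, with $\kappa<1$ close to $1$, and a sufficiently large form on a complement. At any other point a sufficiently large form works. The conditions are convex and persist in a neighbourhood of each point, so a partition of unity gives $h$.

Put $g_\tau=g+\xi(\tau)(h-g)$, where $\xi$ is smooth, $\xi=0$ on $[-1,\frac12]$, $\xi'>0$ on $(\frac12,1]$ and $\xi(1)=1$. We take $\xi(\frac35)$ so close to $1$ that $g_\tau\ge d\hat\Phi_i^2$ for all $i$ and all $\tau\ge\frac35$. Lemma \ref{lma:curv} with $R=2^{1-k}D$ gives the weighted manifold $M_{k+1}=M'\times S^N$. Let $j_{k+1}$ be $j$ followed by the inclusion of $M'$ as the slice over the north pole. Then $j_{k+1}^*G_{k+1}=j^*h$, which gives the first part of \eqref{eq:induction}.

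For the second part consider a curve of length $l$ from $f_{k+1}(p)$ to $f_{k+1}(q)$. If it stays in $\{\zeta\ge\frac35\}$, the functions $\hat\Phi_i$ show that $l\ge d_Z(p,q)-\eps_{k+1}$. Otherwise its projection to the last sphere, which has radius $R$, has length at least $2R\arccos\frac35\ge R$. Its projection to $M_k$ has length at least $(d_Z(p,q)-\eps_k)_+$. By Minkowski's inequality,
\[
l^2\ge(d_Z(p,q)-\eps_k)_+^2+R^2\ge d_Z(p,q)^2-2D\eps_k+R^2\ge d_Z(p,q)^2 .
\]
This completes the induction.

We have built a tower with two spheres added at each step. By Lemma \ref{lma:tower} its limit $X$ belongs to $\cL(K)$. The maps $f_k$ are compatible with the projections, so they define a map $f\colon Z\to X$. By the first part of \eqref{eq:induction} no $f_k$ increases the length of a curve in $Z$, so $f$ is $1$-Lipschitz. By the second part $f$ is an isometric embedding.
\end{proof}

In the last proof a single interval, with a rapidly growing convex potential, replaces the tower of spheres.

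\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $s$ and $y$ be the latitude and longitude on $S^2$. Let $w$ be a continuous function that equals $\sqrt{|y|}$ near $(0,0)$ and is supported in a small neighbourhood of that point. The continuous metric
\[
h=ds^2+\cos^2s\,(dy-w\,ds)^2
\]
satisfies $h\ge ds^2$. Hence the graphs of solutions of $y'=w$ are length minimizing. In particular short arcs of $y=0$ and $y=s_+^2/4$ are geodesics that branch.

Choose a round metric $g<h$ so small that $\Ric_g>Kg$. Take a strictly increasing sequence of smooth metrics that starts from $g$ and converges to $h$ uniformly and sufficiently fast. By interpolating it we obtain a smooth even family $(g_\tau)_{|\tau|<1}$ with
\begin{gather*}
g_\tau=g+O(\tau^4)\ \text{ as }\tau\to0,\qquad\partial_\tau g_\tau>0\ \text{ for }\tau>0,\\
\big(1-C(1-|\tau|)^2\big)h\le g_\tau\le h,
\end{gather*}
for some constant $C$. The metric $G=d\tau^2+g_\tau$ extends continuously to $X=S^2\times[-1,1]$. Its length distance is bi-Lipschitz to the standard one.

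For a function $V$ of $\tau$ we have $\Hess V=V''d\tau^2+\frac12V'\partial_\tau g_\tau$. We look for an even convex $V$ with $\Ric_G+\Hess V\ge KG$. On a strip $|\tau|\le\tau_0$ we have $\Ric_G>KG$ on vectors tangent to $S^2$, so there it suffices that $V''$ is large. For $\tau_0\le|\tau|<1$ it suffices that $V''$ and $|V'|$ exceed a certain continuous function of $|\tau|$. Hence a suitable smooth $V$ on $(-1,1)$ exists.

Let $m$ be the normalization of the finite measure $e^{-V}\vol_G$. It has full support in $X$. For $0<c<1$ the manifold $\{|\tau|\le c\}$ has convex boundary, so with the normalized restriction of $m$ it is an $RCD(K,\infty)$ space. These spaces converge to $X$ as $c\uparrow1$, because $G$ is uniformly continuous. Thus $X$ is an $RCD(K,\infty)$ space.

Finally let $(x(t),1-u(t))$ be a constant speed curve of length $l$ with $u(0)=u(1)=0$. Then $\max u^2\le\int\dot u^2$. Since $g_\tau\ge g$, we also have $\int h(\dot x,\dot x)\le1/C$ when $l$ is small enough. In that case
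\[
l^2\ge\int_0^1\dot u^2\,dt+(1-C\max u^2)\int_0^1h(\dot x,\dot x)\,dt\ge\int_0^1h(\dot x,\dot x)\,dt .
\]
So short geodesics of $(S^2,h)$, placed in $S^2\times\{1\}$, are geodesics of $X$. Therefore $X$ contains branching geodesics.
\end{proof}

\end{document}
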